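\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\SH}{S\mathbb H}\newcommand{\p}{\partial}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\str}{str}
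\DeclareMathOperator{\Ac}{Ac}

\begin{document}

\title[Tate traces on cones]{Tate traces on cones and\\ Rabinowitz Floer theory in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Rabinowitz Floer complex of a Liouville domain is a chain level topological conformal field theory, over any commutative ring. Surfaces of every genus act, with arbitrary inputs and outputs, and the action is compatible with all sewings, including the nonseparating ones. The latter call for traces on a complex of infinite rank. We show that a cone carries such traces along every graph, with one degree shift for each loop, and that they generalize Tate's residue. The product on the cone and the duality isomorphism of Cieliebak and Oancea are two of the operations. As an application we express a nonzero operation of genus one as a residue of operations of genus zero.
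\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Rabinowitz Floer homology $\SH_*(\p W)=SH_{*+n}(\p W)$ of a Liouville domain $W$ of dimension $2n$ can be computed from the cone of a Floer continuation map. Cieliebak and Oancea~\cite{CO} assembled its product from seven operations on the two summands of the cone. From this description they derived Poincar\'e duality, a ring isomorphism between Rabinowitz Floer homology and cohomology. Over a field, the product and the duality belong to a graded Frobenius algebra structure on a Tate vector space~\cite{CHO,COT}, which is compatible with the BV operator~\cite{LO,COS}. These structures live on homology and come from surfaces of genus zero.

One would like them to be part of an action of the chains on all moduli spaces of Riemann surfaces. In positive genus there is an obstacle. Sewing an output of a connected surface to one of its own inputs should correspond to a trace, and sewing two surfaces along several circles involves traces as well. Rabinowitz Floer homology is typically infinite dimensional, and these traces diverge already for cotangent bundles of spheres (Remark~\ref{rem:diverge}).

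In this paper we show that the full theory exists nevertheless. The ordinary trace has to be replaced by a trace of degree $-1$, which is cyclic only up to homotopy. The homotopy is the expression by which Tate~\cite{Ta} defined residues on curves. The cone provides this trace together with all its higher coherences.

\smallskip
{\bf Results of the paper.}
Let $R$ be a commutative ring, $\cA$ a complex of free $R$-modules, and $c\in\cA\otimes\cA$ a cycle of even degree. We do not assume that $c$ is symmetric. Let $V$ be the cone of the induced map $\cA^\vee\to\cA$ and $V'$ its continuous dual. For finite sets $I,O$ let $E_V(I;O)$ be the complex of continuous operations on $V$ with inputs $I$ and outputs $O$ (Example~\ref{ex:EV}). Denote by $\pi_\pm$ the projections onto the two summands of $V$, and by $\nu$ the off-diagonal part of its differential.

\smallskip
{\bf Theorem A (Tate traces)} (= Lemma~\ref{lem:acyclic}, Proposition~\ref{prop:double} and Example~\ref{ex:EV}).
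{\em To every connected directed graph $\Gamma$ is associated a complex $K(\Gamma)$ whose homology is $\Z$, placed in degree $-b_1(\Gamma)$. For every cone $V$ as above there are chain maps
$$
K(\Gamma)\otimes\bigotimes_{v}E_V(I_v;O_v)\longrightarrow E_V(I_\Gamma;O_\Gamma)
$$
compatible with substitution of graphs. For a tree one obtains the usual composition. For a single loop one obtains $\tr f=\str(\nu f)$. For a circle with two vertices one obtains in particular Tate's cocycle
$$
\psi(f,g)=\str(\pi_-f\pi_+g)-\str(\pi_+f\pi_-g).
$$}

We call such a structure a \emph{Tate properad}. Since $K(\Gamma)$ is a resolution of a line, it is a homotopy version of a wheeled properad~\cite{MMS} in which each wheel has degree $-1$. After a shift in degree and a twist by signs, every modular operad $\cO$ is a Tate properad. A \emph{Tate field theory over $\cO$} on $V$ is a morphism to $E_V$ from a Tate properad quasi-isomorphic to this one (Definition~\ref{def:TFT}). Let $\cO^+$ be the properad formed by the operations of $\cO$ with at least one output.

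\smallskip
{\bf Theorem B} (= Theorem~\ref{thm:cone}).
{\em If $\cA$ is a homotopy $\cO^+$-algebra, then the cone of its copairing is a Tate field theory over $\cO$.}

\smallskip
Let $\cM_{g,S}$ be the moduli space of connected Riemann surfaces of genus $g$ whose parametrized boundary circles are labeled by $S\ne\varnothing$. We use the model of~\cite{KSV}, recalled in~\S\ref{sec:data}. Let $\cA$ be the telescope which computes $\SH_*(W)$, and $c$ the copairing defined by a continuation cylinder. The cone $V$ is then the Rabinowitz Floer complex. The following is our main result.

\smallskip
{\bf Theorem C.}
{\em Let $W$ be a Liouville domain of dimension $2n$ with trivialized canonical bundle. Over any commutative ring $R$, the Rabinowitz Floer complex $V$ is a Tate field theory over $C_*(\cM)$. Thus, for all $g\ge0$ and all $I,O$ not both empty, a model for the $k$-chains on $\cM_{g,I\sqcup O}$ acts on $V$ by operations of degree
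$$
k-2ng+(1-2n)(|O|-1),
$$
compatibly with sewing along every connected graph. Moreover:
\begin{enumerate}
\item[(i)] If $R$ is a field, then $H_*(V)$ with the product given by the pair of pants is the ring $\SH_*(\p W)$.
\item[(ii)] The operations with one output preserve $\cA$ and restrict there to the usual Floer operations. The operations without output vanish on $\cA$.
\item[(iii)] The cylinder with one input and one output acts as the identity. The cylinder with two inputs defines a chain isomorphism $PD:V\to V'$ of degree $2n-1$.
\item[(iv)] For every class in $H_*(\cM_{g,I\sqcup O})$, the map $PD$ carries the operation with inputs $I$ and outputs $O$ to the transpose of the operation with inputs $O$ and outputs $I$, up to sign and homotopy.
\end{enumerate}}

The map $PD$ is given by the same matrix as the isomorphism in~\cite[Theorem~H]{CO}. For the point class of $\cM_{0,3}$, part (iv) says that $PD$ is an isomorphism of rings and of coalgebras.

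Compatibility with nonseparating sewing allows one to compute in positive genus. Write $m_x$ for the product with $x$, and $l_x=\{x,\cdot\}$ for the bracket with $x$.

\smallskip
{\bf Theorem D (Residue formula)} (= Theorem~\ref{thm:residue} and Proposition~\ref{prop:spheres}).
{\em There is a class $\gamma\in H_3(\cM_{1,4};\Z)$ whose operation with four inputs is represented, for every $W$ and over every field, by
$$
\psi(m_{\{z,w\}}l_x,\,m_y)\pm\psi(m_{\{x,y\}}l_z,\,m_w)+\tr h .
$$
Here $h$ is any null-homotopy in $E_V$ of $[m_{\{z,w\}}l_x,m_y]\pm[m_{\{x,y\}}l_z,m_w]$. For $W=D^*S^n$ with $n\ge3$ odd, this operation is nonzero on rational homology.}

\smallskip
{\bf Extensions.}
(a) Without the assumption on the canonical bundle, the same proofs give a $\Z/2$-graded theory.
(b) If only trees are allowed, \S\ref{sec:cones} applies to cyclic operads and dioperads. It is conjectured in~\cite[\S1]{CO} that an ``$A_\infty^+$-algebra'' induces a homotopy Frobenius algebra on its cone. The term is not defined there. If it is taken to mean a homotopy $\cO^+$-algebra for the associative cyclic operad $\cO$, then the conjecture is this case of Theorem~B.
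(c) Closed surfaces are included only in the trivial sense that they act by zero. We do not treat Lagrangian boundary conditions.

\smallskip
{\bf Relation to other work.}
Abouzaid, Groman and Varolgunes~\cite{AGV} construct the chain level operations of genus zero with one output on symplectic cochains. We need all genera and several outputs, and we construct these operations in~\S\ref{sec:floer}. For open strings, the $A_\infty$-structure on the cone and its Calabi--Yau property are studied in~\cite{GGV,BJK,Gao}. That operations on the cone should be parametrized by a simplex of weights at the outputs is suggested in~\cite[\S7.2]{CO} and~\cite{LO}. Reading operations with several outputs on $\cA$ as operations on $\cA\oplus\cA^\vee$ is the principle behind pre-Calabi--Yau algebras~\cite{TZ,KTV}.

The complex of acyclic orientations behind $K(\Gamma)$ is of a type studied by Bj\"orner and Welker~\cite{BW}. It also underlies the comparison of ordinary and oriented graph complexes by Willwacher~\cite{Wi} and \v Zivkovi\'c~\cite{Zi}, and we claim no novelty for Lemma~\ref{lem:acyclic}. The collection $K$ is a directed dg version of a hyperoperad of Getzler and Kapranov~\cite{GK}. In~\S\ref{sec:floer} we borrow the edge lengths of Boardman and Vogt~\cite{BV}, Deligne's d\'ecalage~\cite{De}, and the telescope of Abouzaid and Seidel~\cite{AS}.

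\section{Traces on cones}\label{sec:cones}

We use homological gradings and the Koszul sign rule, also for tensor products indexed by unordered finite sets. Properads are defined over $\Z$ and act $R$-linearly.

\subsection{Tate properads}
A \emph{graph} is finite, connected and directed. It may have legs, loops, multiple edges and directed cycles. Each vertex $v$ has a set $I_v$ of inputs and a set $O_v$ of outputs. An edge joins an output, its \emph{tail}, to an input, its \emph{head}. The remaining inputs and outputs are the legs $I_\Gamma,O_\Gamma$. We write $E(\Gamma)$ for the set of edges and $b=b_1(\Gamma)$.

Let $\cU=\Z u_+\oplus\Z u_-$ be the cone of the identity of $\Z$, so that $|u_+|=0$, $|u_-|=1$ and $\p u_-=u_+$. The dual basis of $\cU^\vee$ satisfies $\p u^+=-u^-$. Let $\pi_\pm\in\End(\cU)$ be the two projections and let $\nu\in\End(\cU)$ be the differential. These three maps span a subcomplex $J\subset\End(\cU)$, with
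$$
\p\pi_-=\nu=-\p\pi_+,\qquad \pi_++\pi_-=1 .
$$
A \emph{marking} of $\Gamma$ is a basis element $\theta=\bigotimes_e\theta_e$ of $J^{\otimes E(\Gamma)}$, with $\theta_e\in\{\pi_+,\pi_-,\nu\}$. Keep the edges marked $\pi_+$, reverse those marked $\pi_-$, and delete those marked $\nu$. If the result has no directed cycle, we call $\theta$ \emph{acyclic}. The differential deletes edges, so the acyclic markings span a subcomplex $\Ac(\Gamma)$.

\begin{lemma}\label{lem:acyclic}
The homology of $\Ac(\Gamma)$ is $\Z$, placed in degree $-b$. For any spanning tree $F$ it is generated by the cycle $\theta_F$ which has $1$ on the edges of $F$ and $\nu$ on the other edges.
\end{lemma}

\begin{proof}
Let $m$ be the number of vertices. Loops must be marked $\nu$, which settles the case $m=1$. For $m\ge2$ consider the sphere $S^{m-2}$ of real functions $f$ on the vertices with $\sum f=0$ and $\sum f^2=1$. An edge which is not a loop, together with one of its two directions, determines the open hemisphere on which $f$ increases in that direction. These hemispheres cover the sphere because $\Gamma$ is connected. A family of them has a common point if and only if the corresponding directed edges form no directed cycle, and in that case the intersection is contractible.

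Up to the signs of the basis elements, $\Ac(\Gamma)$ is therefore the augmented chain complex of the nerve of this cover, with the $j$-simplices placed in degree $j+1-|E(\Gamma)|$. By the nerve theorem its homology is $\Z$ in degree $m-1-|E(\Gamma)|=-b$. The edges of $F$ define a subcover, so the inclusion of its nerve is a homotopy equivalence. That nerve is the boundary of a cross-polytope, with fundamental cycle $\theta_F$.
\end{proof}

Let $K(\Gamma)\subset\Ac(\Gamma)$ consist of the cycles of degree $-b$ and of all elements of larger degree. By the lemma we have quasi-isomorphisms
$$
\Ac(\Gamma)\longleftarrow K(\Gamma)\longrightarrow H_{-b}(\Ac(\Gamma)).
$$
Let $\Gamma'$ be obtained from $\Gamma$ by substituting a graph $\Gamma_v$ for each vertex $v$. Acyclic markings of $\Gamma$ and of the $\Gamma_v$ combine to an acyclic marking of $\Gamma'$. Indeed, a directed cycle in $\Gamma'$ would either lie in some $\Gamma_v$ or project to a closed directed path in $\Gamma$. Since Betti numbers add, we obtain associative chain maps
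\begin{equation}\label{eq:subst}
K(\Gamma)\otimes\bigotimes_vK(\Gamma_v)\longrightarrow K(\Gamma').
\end{equation}

\begin{definition}
A \emph{Tate properad} consists of complexes $E(I;O)$, functorial for bijections of the finite sets $I$ and $O$, and of chain maps
$$
K(\Gamma)\otimes\bigotimes_vE(I_v;O_v)\longrightarrow E(I_\Gamma;O_\Gamma),
$$
called \emph{contractions}. They are required to be natural for isomorphisms of graphs, equal to the identity for graphs without edges, and associative with respect to~\eqref{eq:subst}. Morphisms are equivariant chain maps which commute with all contractions.
\end{definition}

Three cases will be used below. For a tree we have $K(\Gamma)=\Z\cdot1^{\otimes E(\Gamma)}$, so composition along trees is strictly associative. For one vertex with one loop we have $K(\Gamma)=\Z\nu$, which gives a chain map $\tr$ of degree $-1$. Finally, let $f$ and $g$ each have a distinguished input and output, and join them in a circle. We write $\psi(f,g)$ for the contraction with $\pi_-\otimes\pi_+-\pi_+\otimes\pi_-$, where the first factor belongs to the edge leaving $f$. The boundary of this element is $\nu\otimes1-1\otimes\nu$. Hence
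\begin{equation}\label{eq:psi}
[\p,\psi](f,g)=\tr\,[f,g],\qquad\text{where } [f,g]=fg-(-1)^{|f||g|}gf .
\end{equation}

\subsection{The double of a properad}
A \emph{properad} $P$ consists of complexes $P(I;O)$, associative compositions along graphs without directed cycles, and an identity. A \emph{copairing} is a cycle $c\in P(\varnothing;\{1,2\})$ of even degree $-d$.

Fix $I,O$ and put $S=I\sqcup O$. The complex $\cU^{\otimes O}\otimes(\cU^\vee)^{\otimes I}$ has a basis $w_T$ indexed by the subsets $T\subset S$, where $w_T$ has the factors
$$
u_+\text{ on }O\cap T,\qquad u_-\text{ on }O\setminus T,\qquad u^-\text{ on }I\cap T,\qquad u^+\text{ on }I\setminus T .
$$
Thus $|w_T|=|O|-|T|$, and $\p w_T=\sum_{s\notin T}\epsilon(T,s)\,w_{T\cup s}$ for certain signs $\epsilon(T,s)$.

For $x\in P(S\setminus T;T)$ and $s\notin T$, let $x\circ_sc$ be obtained by joining one output of $c$ to the input $s$ and giving the name $s$ to the other output of $c$. We join the first output if $s\in O$, and the second one if $s\in I$. The \emph{double} of $(P,c)$ is
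\begin{equation}\label{eq:double}
\begin{gathered}
DP(I;O)=\bigoplus_{T\subset S}P(S\setminus T;T)\otimes w_T,\\
\p(x\otimes w_T)=\p x\otimes w_T+(-1)^{|x|}\sum_{s\notin T}\epsilon(T,s)\,(x\circ_sc)\otimes w_{T\cup s}.
\end{gathered}
\end{equation}
We give $x\otimes w_T$ the degree $|x|+|w_T|+d(|T|-|O|)$. The last summand is even and affects no sign. We have $\p^2=0$ because the maps $\circ_sc$ are commuting chain maps of even degree.

To define the contractions, let $\theta$ be an acyclic marking of $\Gamma$ and place $x_v\otimes w_{T_v}$ at the vertex $v$. Since $\cU$ has finite rank, we can contract the tensors $w_{T_v}$ along $\Gamma$ in the ordinary way, inserting $\theta_e$ on the edge $e$. Call an end of an edge \emph{occupied} if it belongs to one of the $T_v$. Call $e$ \emph{matched} in the following three cases:
\begin{itemize}
\item $\theta_e=\pi_+$ and only the tail is occupied;
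\item $\theta_e=\pi_-$ and only the head is occupied;
\item $\theta_e=\nu$ and neither end is occupied.
\end{itemize}
The contraction of the $w_{T_v}$ is zero unless all edges are matched. If they are, it equals $\pm w_T$, where $T$ consists of the legs which lie in some $T_v$.

In the matched case each edge marked $\pi_\pm$ joins an output of one $x_v$ to an input of another. On each edge marked $\nu$ we insert $c$, joining its first output to the tail and its second output to the head. The resulting graph has no directed cycle because $\theta$ is acyclic, so we can compose in $P$. We define the contraction in $DP$ as the tensor product of this composition with the contraction of the $w_{T_v}$, with the Koszul sign. In the unmatched case we define it to be zero.

\begin{proposition}\label{prop:double}
The double $DP$ is a Tate properad. A morphism of properads which preserves the copairings induces a morphism of the doubles, and a quasi-isomorphism induces a quasi-isomorphism.
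\end{proposition}

\begin{proof}
Naturality and associativity hold in each of the two tensor factors. We check that the contractions are chain maps. The terms which involve the differential of $P$ agree by the Leibniz rule and $\p c=0$. The remaining identity is obtained from the Leibniz rule for the contraction of $\theta\otimes\bigotimes_vw_{T_v}$ by multiplying each nonzero term with a composition in $P$. So it suffices to show that terms which cancel there receive the same factor.

Suppose that all edges are matched. If the differential acts on a marking or on an end of an edge, that edge becomes unmatched and the term vanishes. If it acts on a leg $s$, then the factor on both sides is the composition of the $x_v$ followed by $\circ_sc$.

Suppose that some edge is unmatched. Then the contraction is zero. Applying the differential first produces a nonzero term only if exactly one edge $e$ is unmatched, $\theta_e=\pi_\pm$, and neither end of $e$ is occupied. In this case there are two terms. One replaces $\theta_e$ by $\nu$. The other occupies the tail if $\theta_e=\pi_+$, and the head if $\theta_e=\pi_-$. In both terms $c$ is inserted on $e$, with its first output at the tail and its second output at the head. So the two factors agree.

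Functoriality is clear. The last assertion follows from the finite filtration by $|T|$.
\end{proof}

\begin{example}[Operations on a cone]\label{ex:EV}
Let $\cA$ be a complex of free $R$-modules, and let $c$ be a copairing in the properad $\End_\cA(I;O)=\Hom(\cA^{\otimes I},\cA^{\otimes O})$. We put $E_V=D\End_\cA$. Its components with one leg are
$$
V=(\cA\otimes u_+)\oplus(\cA^\vee\otimes u_-),\qquad V'=(\cA^\vee\otimes u^+)\oplus(\cA\otimes u^-).
$$
The first is the cone of the map $\cA^\vee\to\cA$, $\phi\mapsto(\phi\otimes1)c$. The second is its continuous dual, if $\cA$ is regarded as discrete and $\cA^\vee$ as linearly compact.

By attaching elements of $V$ and $V'$ to the legs we identify $E_V(I;O)$ with a complex of multilinear forms on $V^I\times(V')^O$, which we call \emph{continuous}. They are characterized as follows: if some arguments are fixed in the summands $\cA$ and all others range over the summands $\cA^\vee$, then the form is given by an element of an algebraic tensor power of $\cA$. Contraction along $\Gamma$ is the usual sum over dual bases with the operators $\theta_e$ inserted. Here $\pi_\pm$ are the projections onto the summands of $V$, and $\nu$ is the off-diagonal part of its differential. Acyclicity of the marking makes this sum finite. In particular $\tr$ and $\psi$ are given by the formulas in Theorem~A, which is thereby proved.
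\end{example}

\subsection{Field theories on cones}
Let $\cO$ be a dg modular operad~\cite{GK} with a symmetric unit $1\in\cO(0,\{1,2\})$. We only use the complexes $\cO(g,S)$ with $S\neq\varnothing$. Fix an even integer $d$, and let $\cO(I;O)$ be the sum over $g$ of the complexes $\cO(g,I\sqcup O)$ with degrees lowered by $d(g+|O|-1)$. This quantity is additive under composition along any graph.

We call a properad \emph{positive} if $P(I;\varnothing)=0$ for all $I$. Let $\cO^+$ be the positive properad with $\cO^+(I;O)=\cO(I;O)$ for $O\ne\varnothing$. The unit of $\cO$ provides both its identity and a copairing of degree $-d$. Let $\Z^+$ be the positive properad which is $\Z$ whenever $O\ne\varnothing$, with copairing $1$. Since inserting the unit changes nothing, we have
\begin{equation}\label{eq:DO}
D\cO^+=\cO\otimes D\Z^+ .
\end{equation}
Here $D\Z^+(I;O)$ is the span of the $w_T$ with $T\ne\varnothing$. It contains
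$$
L(I;O)=\Z\cdot\p w_\varnothing ,
$$
which is a line of degree $|O|-1$ if $S\ne\varnothing$, and is zero if $S=\varnothing$.

\begin{lemma}\label{lem:L}
The collection $L$ is a Tate subproperad of $D\Z^+$, and the inclusion is a chain homotopy equivalence in each component. The complex $K(\Gamma)$ acts on $L$ through $H_{-b}(\Ac(\Gamma))$. If $\Gamma$ has a leg, the resulting map
$$
H_{-b}(\Ac(\Gamma))\otimes\bigotimes_vL(I_v;O_v)\longrightarrow L(I_\Gamma;O_\Gamma)
$$
is an isomorphism.
\end{lemma}

\begin{proof}
Let $S\neq\varnothing$. The complex $\cU^{\otimes O}\otimes(\cU^\vee)^{\otimes I}$ is acyclic, and $D\Z^+(I;O)$ is obtained by removing its top degree, which is spanned by $w_\varnothing$. Hence $L(I;O)$ is the group of cycles in the top degree $|O|-1$ of $D\Z^+(I;O)$, and there is no other homology. The complexes are free and bounded, so the inclusion is a homotopy equivalence.

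The line $\bigotimes_vL(I_v;O_v)$ has degree $\sum_v(|O_v|-1)=|O_\Gamma|-1+b$. Therefore the elements of $K(\Gamma)$ of degree $>-b$ act on it by zero, and so do their boundaries. The cycles of degree $-b$ send it to cycles of top degree, that is, into $L$.

For the last assertion we use the generator $\theta_F$ and contract one edge at a time, beginning with those of $F$. For an edge marked $1$, with tail at the first of its two vertices, the contraction of $w_\varnothing\otimes\p w_\varnothing$ is $\pm w_\varnothing$. This is because only the term of $\p w_\varnothing$ in which the head is occupied contributes. For a loop marked $\nu$, the contraction of $w_\varnothing$ is $\pm w_\varnothing$. Applying $\p$ to these two identities, we see that generators are sent to generators.
\end{proof}

Thus $\cO\otimes L$ is a Tate properad. It is $\cO$ with shifted degrees and twisted signs. Each $\theta_F$ acts on it by plus or minus the composition of $\cO$ along $\Gamma$, and the elements of $K(\Gamma)$ of higher degree act by zero.

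\begin{definition}\label{def:TFT}
(a) A \emph{Tate field theory over $\cO$} on a cone $V$ consists of a Tate properad $\cQ$, a morphism $\cQ\to E_V$, and a zigzag of quasi-isomorphisms of Tate properads between $\cQ$ and $\cO\otimes L$.

(b) A \emph{homotopy $\cO^+$-algebra} consists of a complex $\cA$ of free $R$-modules, a positive properad with copairing $(P,c)$, a morphism $P\to\End_\cA$, and a zigzag of quasi-isomorphisms of positive properads with copairing between $(P,c)$ and $(\cO^+,1)$.
\end{definition}

\begin{theorem}\label{thm:cone}
Let $\cA$ be a homotopy $\cO^+$-algebra and $V$ the cone of its copairing. Then $\cQ=DP$ defines a Tate field theory over $\cO$ on $V$, with the following properties.
\begin{enumerate}
\item[(a)] For each $s\in S$ the projection $\cQ(I;O)\to P(S\setminus s;s)\otimes w_{\{s\}}$ is a quasi-isomorphism. Up to sign it respects the identifications of both homologies with that of $\cO$.
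\item[(b)] The operations with one output preserve $\cA\subset V$ and act there through $P$. The operations without output vanish on $\cA$.
\item[(c)] The unit of $\cO$ with one input and one output is represented by the identity of $V$. With two inputs it is represented by a pairing which induces a chain isomorphism $PD:V\to V'$ of degree $d-1$.
\item[(d)] For every class in $H_*(\cO(g,I\sqcup O))$, the map $PD$ carries the operation of type $(I;O)$ to the transpose of the operation of type $(O;I)$, up to sign and homotopy.
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition~\ref{prop:double} gives a morphism $DP\to E_V$ and a zigzag of quasi-isomorphisms between $DP$ and $D\cO^+$. By~\eqref{eq:DO} and Lemma~\ref{lem:L}, the inclusion $\cO\otimes L\to D\cO^+$ is a quasi-isomorphism of Tate properads. This proves the first assertion.

(a) For a positive properad the projection is a chain map, and it is natural along the zigzag. Its restriction to $\cO\otimes L\subset D\cO^+$ is an isomorphism, because $w_{\{s\}}$ has coefficient $\pm1$ in $\p w_\varnothing$.

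(b) On arguments from $\cA\otimes u_+$, only the summands with $\varnothing\ne T\subset O$ contribute.

(c) The cycle $\id\otimes u_+\otimes u^++\id\otimes u_-\otimes u^-$ acts as the identity, and it represents the unit by (a). Let $\tau c$ be $c$ with its outputs exchanged. Since the unit of $\cO$ is symmetric, there is $Q\in P(\varnothing;\{1,2\})$ with $\p Q=\tau c-c$. By~\eqref{eq:double},
$$
p=\id\otimes u^-\otimes u^++\id\otimes u^+\otimes u^--Q\otimes u^-\otimes u^-
$$
is a cycle in $\cQ(\{1,2\};\varnothing)$. By (a) it represents the unit, for one of the two generators of $L$. The induced map $V\to V'$ is triangular, with diagonal entries the identities of $\cA$ and $\cA^\vee$ up to sign, and with off-diagonal entry given by $Q$. Hence it is an isomorphism.

(d) In $H_*(\cQ)=H_*(\cO)\otimes L$, attaching $[p]$ to an output turns it into an input and preserves the class in $H_*(\cO)$ up to sign. So the two operations give the same form on $V^{I\sqcup O}$, up to sign and homotopy, once $V'$ is identified with $V$ through $PD$.
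\end{proof}

\section{Floer operations with at least one output}\label{sec:floer}

In this section we show that the symplectic chain complex is a homotopy $C_*(\cM)^+$-algebra, with $d=2n$. We make no consistent choice of Floer data. Instead we filter the space of all Floer data by the index of the solutions. The analytic inputs are the standard compactness, transversality, gluing and orientation theorems for Floer's equation on exact manifolds, applied to compact families of domains~\cite{Sc,AS,Ri,Ab}. We state them where they are used.

\subsection{Spaces of Floer data}\label{sec:data}
Following~\cite{KSV}, a point of $\cM_{g,S}$ is a stable curve of genus $g$ marked by $S\neq\varnothing$, with a tangent ray at each marked point and, at each node, a ray in the tensor product of the two tangent lines. This is a manifold with corners which is homotopy equivalent to the space of surfaces with parametrized boundary. We let $\cM_{0,1}$ be a point. We let $\cM_{0,2}$ be the circle of rays in $T_0\mathbb P^1\otimes T_\infty\mathbb P^1=\mathbb C$, with unit the positive ray. Composition joins marked points to nodes and then contracts unstable spheres; this last identification transports the rays across a sphere with two special points. The singular chains $\cO=C_*(\cM)$, with the shuffle product, form a unital modular operad.

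Let $\vartheta$ be the Liouville form on the completion $\widehat W$, let $r$ be the radial coordinate, and fix a cylindrical almost complex structure $J_\infty$ on $\{r\ge1\}$. Choose slopes $0<\lambda_1<\lambda_2<\cdots$ which tend to infinity and are not periods of Reeb orbits. For each $j$ choose a regular pair $(H_j,J_j)$, with $H_j$ nondegenerate, which equals $(\lambda_jr,J_\infty)$ on $\{r\ge1\}$. Put $F_j=FC_{*+n}(H_j)$. We refer to the indices $j$ as \emph{colors}.

A \emph{piece} is a compact connected Riemann surface $\Sigma$ with the following data.
\begin{itemize}
\item Each boundary circle is an input or an output, has a color, and has a germ of holomorphic collar coordinates $(s,t)$. The vector $\p_s$ points outwards at the inputs and inwards at the outputs.
\item There are a form $\mathbf H\in\Omega^1(\Sigma;C^\infty(\widehat W))$ and a family $\mathbf J$ of compatible almost complex structures. They equal $(H_jdt,J_j)$ near each circle of color $j$.
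\item On $\{r\ge1\}$ we have $\mathbf J=J_\infty$ and $\mathbf H=r\beta$, where $\beta\in\Omega^1(\Sigma)$ satisfies $d\beta\le0$ and $d\beta\not\equiv0$.
\end{itemize}
By Stokes' theorem the slopes of a piece satisfy
\begin{equation}\label{eq:slopes}
\sum_{\text{inputs}}\lambda<\sum_{\text{outputs}}\lambda .
\end{equation}
In particular a piece has an output. It has no automorphisms which fix the boundary.

A \emph{configuration} is a graph with a piece at each vertex and a \emph{neck length} $\ell_e\in[0,\infty]$ on each edge, such that the colors at the two ends of each edge agree. If $\ell_e<1$, we identify the configuration with the one obtained by contracting $e$ and sewing in the cylinder $[0,\ell_e]\times S^1$ with the data $(H_jdt,J_j)$. A smooth family of configurations over a manifold with corners is given locally by a fixed graph, smooth families of pieces with collars of uniform width, and smooth functions $\ell_e$. Here $1/\ell$ is the coordinate near $\ell=\infty$. On overlaps the local descriptions must be isomorphic after sewing necks of length $<1$.

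Fix the genus $g$ and the colored legs. Let $\cX$ be the set of configurations and $\cD\subset\cX$ the set of single pieces. Chains and homology of these sets and of their subsets are defined using smooth families over simplices. \emph{Concatenation} along a graph, with new necks of infinite length, is strictly associative. With the shuffle product it makes the complexes $C_*(\cX)$ a colored properad without identities.

Sew all finite necks of a configuration and attach half-infinite cylinders to the remaining circles. We call the resulting punctured surfaces its \emph{components}. Replacing the infinite necks by nodes, remembering the rays $t=0$ and stabilizing, we obtain a forgetful map $\cX\to\cM_{g,S}$. It is continuous on families and commutes with concatenation.

A \emph{solution} on a configuration is a choice, on each component, of a finite energy solution of $(du-X_{\mathbf H})^{0,1}=0$. We impose no matching condition at the infinite necks. Its \emph{index} is the sum of the Fredholm indices. For $k\ge0$ put
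$$
\cX_k=\{x\in\cX: \text{every solution on $x$ has index}\ge-k\},\qquad\cD_k=\cD\cap\cX_k .
$$
We also put $\cX_k=\varnothing$ for $k<0$, and $\cX_\infty=\cX$. A concatenation of elements of the sets $\cX_{k_v}$ lies in $\cX_{\sum k_v}$.

\begin{lemma}\label{lem:spaces}
(a) In every family, the parameters which belong to $\cX_k$ form an open set.

(b) The inclusion $\cD_k\to\cX_k$ induces an isomorphism on homology for all $k\le\infty$.

(c) If~\eqref{eq:slopes} holds, then $\cX\to\cM_{g,S}$ induces an isomorphism on homology.
\end{lemma}

\begin{proof}
(a) By the maximum principle~\cite[Lemma~7.2]{AS} all solutions lie in $W$. Exactness bounds their energy over compact families and excludes bubbling. By Floer compactness, solutions on a convergent sequence of configurations have a subsequence which converges to a solution on the limit together with some Floer trajectories, and the total index is preserved. The trajectories have nonnegative index because the pairs $(H_j,J_j)$ are regular. So the existence of a solution of index $<-k$ is a closed condition.

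(b) Let $\cX^{\rm fin}_k\subset\cX_k$ consist of the configurations without infinite necks. Choose a smooth semiflow on $[0,\infty]$ which fixes $[0,2]$ pointwise and moves $\infty$ into the interior. Applied to all necks, it is compatible with our identification and keeps finite necks finite. By (a) and compactness, a given chain in $\cX_k$ stays in $\cX_k$ for a short time. Hence $H_*(\cX_k,\cX_k^{\rm fin})=0$.

On $\cX_k^{\rm fin}$ consider the following homotopy. At time $\sigma\in[0,1]$ replace each length $\ell$ by $(1-\sigma)\ell$, and prolong the two adjacent collars by cylinders of length $\sigma\ell/2$. This does not change the Floer equation, and it is a deformation retraction onto $\cD_k$.

(c) On a fixed surface the forms $\mathbf H$ make up a convex set, which is nonempty by~\eqref{eq:slopes}, and the space of all $\mathbf J$ is contractible. These data can therefore be chosen over any simplex of surfaces, extending a given choice on its faces. So $\cD$ has the homology of the space of surfaces with parametrized boundary. Now apply (b) with $k=\infty$.
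\end{proof}

\subsection{Counting solutions}
Call a simplex in $\cD$ \emph{regular} if the parametrized moduli spaces are cut out transversally over the interior of each of its faces, including the simplex itself. A regular $k$-simplex lies in $\cD_k$.

Any finite set of simplices can be made regular by an arbitrarily small homotopy which is compatible with faces and fixes the regular simplices. This follows from the Sard--Smale theorem, by induction on the dimension, using perturbations of $\mathbf H$ which vanish on the collars and on $\{r\ge1\}$. These perturbations suffice, because no solution $u$ maps the open set $\{d\beta<0\}$ into $\p W$. Indeed, the complex linear map $Du=du-X_{\mathbf H}$ would there take values in $T\p W$, hence in the contact distribution. This would give $u^*\vartheta=\beta$ and $d\beta=u^*d\vartheta=d\vartheta(Du\,\cdot,Du\,\cdot)\ge0$.

Let $i\le k$. Perturbing a relative $i$-cycle of $(\cD,\cD_k)$ moves it into $\cD_i\subset\cD_k$, while its boundary stays in $\cD_k$ by Lemma~\ref{lem:spaces}(a). Together with Lemma~\ref{lem:spaces}(b), this gives
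\begin{equation}\label{eq:conn}
H_i(\cX,\cX_k)=0\qquad\text{for }i\le k .
\end{equation}

For a regular $k$-simplex $z$, the signed count of the solutions of index $-k$ defines a map
$$
\Phi(z):\bigotimes_{\text{inputs}}F_j\longrightarrow\bigotimes_{\text{outputs}}F_j .
$$
By the index formula it has degree $k-2n(g+|O|-1)$. The ends of the one-dimensional moduli spaces give the usual relation $[\p,\Phi(z)]=\Phi(\p z)$. Signs are determined by the standard coherent orientations. A shuffle product of regular simplices need not be regular, so we use a larger complex:
$$
\cP_k=\{z\in C_k(\cX_k):\ \p z\in C_{k-1}(\cX_{k-1})\}.
$$

\begin{proposition}\label{prop:count}
The complexes $\cP\subset C_*(\cX)$ are closed under concatenation, and the inclusion is a quasi-isomorphism. The count $\Phi$ extends to a chain map on $\cP$ which takes concatenation along graphs without directed cycles to composition.
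\end{proposition}

\begin{proof}
Closure under concatenation follows from the multiplicativity of the filtration and the Leibniz rule. By~\eqref{eq:conn} every class in $H_k(\cX)$ is represented by a cycle in $\cX_k$, and such a cycle belongs to $\cP_k$. If a cycle $z\in\cP_k$ bounds a chain $y$ in $\cX$, then by~\eqref{eq:conn} we can change $y$ by a boundary so that it lies in $\cX_{k+1}$. Then $y\in\cP_{k+1}$. So the inclusion is a quasi-isomorphism.

The natural map
$$
\cP_k\longrightarrow H_k(\cX_k,\cX_{k-1})\cong H_k(\cD_k,\cD_{k-1})
$$
takes the differential to the connecting homomorphism. By perturbation and openness, every class on the right is represented by a regular chain $z$. Suppose that the class of $z$ is zero, so that $z=\p y+z'$ with $y\in C_{k+1}(\cD_k)$ and $z'\in C_k(\cD_{k-1})$. After a small perturbation which fixes $z$, we may assume that $y$ and $z'$ are regular. There is no solution of index $-k-1$ over $y$, and none of index $-k$ over $z'$. Thus $\Phi(z)=[\p,\Phi(y)]+\Phi(z')=0$. Hence $\Phi$ is well defined on $H_k(\cD_k,\cD_{k-1})$, and it induces a chain map on $\cP$.

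Concatenation is well defined on the groups $H_k(\cX_k,\cX_{k-1})$. It is therefore enough to prove multiplicativity for regular simplices $z_v$ in $\cD$, of dimensions $k_v$. Put $k=\sum k_v$. By the proof of Lemma~\ref{lem:spaces}(b), the class of their concatenation is represented in $(\cD_k,\cD_{k-1})$ by the family over $\prod_v\Delta^{k_v}$ obtained by sewing in necks of a large finite length $\ell$.

As $\ell\to\infty$, solutions of index $-k$ in this family converge to tuples of solutions over the $z_v$, together with Floer trajectories. The solution over $z_v$ has index at least $-k_v$. Hence it has index exactly $-k_v$, it lies over the interior of $\Delta^{k_v}$, and no trajectories occur. By the gluing theorem, for large $\ell$ the solutions of index $-k$ are regular and correspond bijectively to such tuples with matching orbits. The coherent orientations give the Koszul signs. So the count over the product of simplices is the composition of the maps $\Phi(z_v)$. A small perturbation over the product does not change this count, and a generic one makes all simplices of the shuffle triangulation regular.
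\end{proof}

From now on we lower the degrees in $\cP$ by $2n(g+|O|-1)$, and we write $\cP^g$ for the part of genus $g$. We also adjoin an identity for each color. It acts as the identity of $F_j$, and the forgetful map sends it to the unit of $\cO$.

\subsection{The telescope}
Choose regular pieces $\kappa_j$ with one input of color $j$ and one output of color $j+1$, and a regular piece $c$ with two outputs of color $1$. We choose the underlying surfaces to be untwisted annuli, so that they all map to the unit of $\cM_{0,2}$.

Let $\cT$ be the cellular chain complex of $[1,\infty)$, with vertices $v_j$ and edges $e_j=[j,j+1]$. We give both $v_j$ and $e_j$ the color $j$. The \emph{symplectic chain complex} is
$$
\cA=\bigoplus_jF_j\otimes(\Z v_j\oplus\Z e_j).
$$
Its differential is the sum of the Floer differential and the map
$$
\delta(x\otimes v_j)=0,\qquad \delta(x\otimes e_j)=(-1)^{|x|}\bigl(\Phi(\kappa_j)x\otimes v_{j+1}-x\otimes v_j\bigr).
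$$
Its homology is $\SH_*(W)$.

\begin{proposition}\label{prop:telescope}
The complex $\cA$ is a homotopy $C_*(\cM)^+$-algebra with copairing $c\otimes v_1\otimes v_1$.
\end{proposition}

\begin{proof}
Let $\sigma$ and $\sigma'$ run over the tuples of cells indexed by $I$ and $O$, respectively, and put
$$
P(I;O)=\bigoplus_g\prod_{\sigma}\bigoplus_{\sigma'}\cP^g(\text{colors of }\sigma;\text{colors of }\sigma')\otimes\Hom(\Z\sigma,\Z\sigma').
$$
The product is taken in each degree. The elements of $P$ are matrices with entries in $\cP$, with finitely many nonzero entries for each $\sigma$. They can therefore be composed along graphs without directed cycles. The map $\delta$ is induced by such a matrix, which is closed and has square zero. We equip $P$ with the sum of the differential of $\cP$ and the commutator with this matrix. Then $P$ is a positive properad, it acts on $\cA$ through $\Phi$, and $c\otimes v_1\otimes v_1$ is a copairing.

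Since the $\kappa_j$ map to the unit, the forgetful map induces a morphism from $P$ to the positive properad given for $O\neq\varnothing$ by
$$
P^\flat(I;O)=\bigoplus_g\Hom\bigl(\cT^{\otimes I},\,\cO(g,I\sqcup O)\otimes\cT^{\otimes O}\bigr),
$$
with the usual even shifts. We claim that it is a quasi-isomorphism. Fix $g$ and filter both sides by the number of edges in $\sigma$. This filtration is finite, and its graded pieces are products over $\sigma$. For fixed $\sigma$ the factor of $P$ is an iterated telescope. Its homology is the direct limit of $H_*(\cP^g)$ as the colors of the outputs tend to infinity. Since $O\ne\varnothing$, inequality~\eqref{eq:slopes} eventually holds. By Lemma~\ref{lem:spaces}(c) and Proposition~\ref{prop:count}, the limit maps isomorphically onto $H_*(\cM_{g,I\sqcup O})$. This is the homology of the corresponding factor of $P^\flat$, and the claim follows.

The complex $\cT$ is homotopy equivalent to $\Z$, so each component of the properad $\End_\cT$ has homology $\Z$ in degree zero. Let $\End_\cT^{\ge0}$ be the subproperad formed by the cycles of degree zero and the elements of positive degree. We obtain quasi-isomorphisms of positive properads
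$$
P\longrightarrow P^\flat\longleftarrow\cO^+\otimes\End_\cT^{\ge0}\longrightarrow\cO^+\otimes H_0(\End_\cT)=\cO^+ .
$$
They preserve the copairings if we use $1\otimes v_1\otimes v_1$ in the two middle terms.
\end{proof}

\section{The Rabinowitz Floer complex}\label{sec:RFC}

We define the \emph{Rabinowitz Floer complex} $V$ to be the cone of the copairing in Proposition~\ref{prop:telescope}. By Theorem~\ref{thm:cone} it is a Tate field theory over $C_*(\cM)$. A $k$-chain acts with degree $k-2n(g+|O|-1)+|O|-1$, and parts (ii)--(iv) of Theorem~C are parts (b)--(d) of that theorem. The next proposition is part (i), and it completes the proof of Theorem~C.

\begin{proposition}\label{prop:ring}
If $R$ is a field, then $H_*(V)$ is isomorphic as a ring to $\SH_*(\p W)$.
\end{proposition}

\begin{proof}
\emph{Step 1. The product of~\cite{CO}.}
An output for $H_M$ is the same as an input for the Hamiltonian $-H_M(-t)$, whose Floer complex is the shifted dual of $F_M$. A regular untwisted annulus $c_{M,N}$ with outputs of colors $M$ and $N$ is therefore a continuation cylinder from slope $-\lambda_M$ to slope $\lambda_N$. Let $C^{M,N}$ be the cone of this continuation map. By~\cite[Theorem~C and its proof in \S4.1]{CO},
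$$
\SH_*(\p W)\cong\varinjlim_N\varprojlim_MH_*(C^{M,N}),
$$
and the product is induced by chain maps $C^{M,N}\otimes C^{M,N}\to C^{M',N'}$. We may assume that
\begin{equation}\label{eq:window}
2\lambda_N<\lambda_{N'},\qquad \lambda_N+\lambda_{M'}<\lambda_M .
\end{equation}

Let $I=\{1,2\}$ and $O=\{o\}$, and form the complex $\cY=\bigoplus_{T\ne\varnothing}\cP^0(S\setminus T;T)\otimes w_T$ as in~\eqref{eq:double}. The legs $1,2$ have color $M$ if they are in $T$ and color $N$ otherwise, and their copairing is $c_{M,N}$. The leg $o$ has color $N'$ if it is in $T$ and color $M'$ otherwise, and its copairing is $c_{M',N'}$. By~\eqref{eq:window}, inequality~\eqref{eq:slopes} holds for all seven sets $T$. So the forgetful map $\cY\to C_*(\cM_{0,3})\otimes D\Z^+(I;O)$ is a quasi-isomorphism. Consequently $H_0(\cY)=\Z$, and the class of a cycle is the number of points in its component $T=\{o\}$.

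The product in~\cite[\S3]{CO} is assembled from three points, three intervals and one triangle of Floer data:
$$
\begin{array}{c|ccccccc}
\text{operation}&\mu&m_R&m_L&\tau_L&\tau_R&\sigma&\beta\\\hline
T&\{o\}&\{1\}&\{2\}&\{1,o\}&\{2,o\}&\{1,2\}&\{1,2,o\}.
\end{array}
$$
The faces of the simplex indexed by $T$ are the simplices indexed by the sets $T\setminus s$, concatenated with a continuation cylinder at $s$. Suitably oriented, the seven simplices thus form a cycle in $\cY$ of class $1$. On these simplices $\Phi$ agrees with the counts in~\cite{CO}, because the rigid solutions lie over their interiors and persist for a short time under the semiflow which shortens the necks. It follows that \emph{every} cycle of class $1$ in $\cY$ induces the product of~\cite{CO} on homology.

\emph{Step 2. Comparison with $V$.}
Let $\cA^N$ be the part of the telescope over $[1,N]$, and let $V^{M,N}$ be the cone of $(\cA^M)^\vee\to\cA^N$. Then $V=\varinjlim_N\varprojlim_MV^{M,N}$. The complexes $V^{M,N}$ are finite dimensional, so homology commutes with both limits.

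The inclusion $F_N\to\cA^N$ is a homotopy equivalence. The entries of its homotopy inverse and of the homotopy are sums of identities and concatenations of the $\kappa_j$. The inverses send $c$ to a broken annulus, which is homologous to $c_{M,N}$ in $\cP$. We obtain mutually inverse homotopy equivalences between $V^{M,N}$ and $C^{M,N}$, given by triangular matrices with entries in $\cP$.

Let $m\in DP(I;O)$ be a cycle of genus zero which represents the pair of pants. By the finiteness condition in the definition of $P$, for every $N$ there is an $N'$ with the following property: for every $M'$ and all sufficiently large $M$, the cycle $m$ induces a map $V^{M,N}\otimes V^{M,N}\to V^{M',N'}$. Composing with the equivalences above, we obtain a cycle of class $1$ in $\cY$. By Step~1 the two products agree on homology.

The same argument with one input shows that the isomorphisms $H_*(V^{M,N})\cong H_*(C^{M,N})$ commute with those maps of the two systems which strictly decrease $M$ and strictly increase $N$. This is enough to identify the limits.
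\end{proof}

\begin{remark}[Choices]\label{rem:choices}
Given two choices of $(H_j,J_j,\kappa_j,c)$, we can admit both sets of colors in~\S\ref{sec:floer} and label each leg by one of the two telescopes. Edges then join legs with equal labels, and $\circ_sc$ uses the copairing which belongs to the label of $s$. The proofs are unchanged. They give a theory with two labels which restricts to the two given ones. In it, the cylinders with different labels at their ends are mutually inverse homotopy equivalences which intertwine all operations up to homotopy.
\end{remark}

\section{A residue formula in genus one}\label{sec:residue}

In this section $R$ is a field. We begin by noting that the single loop is invisible on homology. The information about positive genus is carried by the homotopies, such as $\psi$.

\begin{lemma}\label{lem:null}
The map $\tr$ on $E_V$ is null-homotopic.
\end{lemma}

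\begin{proof}
Regard $c$ as a cycle in $V'\otimes V$, by means of the subcomplexes $\cA\subset V'$ and $\cA\subset V$. Up to sign, $\tr$ attaches this cycle to the two distinguished legs. So it suffices to show that $c$ is a boundary in $V'\otimes V$. In $\cA\otimes\cA$ it is homologous to a finite sum $\sum b_i\otimes a_i$, where all factors are cycles and the classes $[b_i]$ are linearly independent. Choose cocycles $b^i\in\cA^\vee$ dual to the $b_i$. The boundary of $b^i\otimes u_-$ in $V$ is homologous in $\cA$ to $\pm a_i$. Hence each $a_i$ is a boundary in $V$, and the claim follows.
\end{proof}

Let $E$ be a Tate properad. Consider finitely many pairs of cycles $f_j,g_j$, each with a distinguished input and output, such that $\sum_j[f_j,g_j]=\p h$ for some $h$. Since $\tr$ anticommutes with $\p$, equation~\eqref{eq:psi} shows that
\begin{equation}\label{eq:res}
\operatorname{Res}(f,g)=\sum_j\psi(f_j,g_j)+\tr h
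\end{equation}
is a cycle. Its class modulo $\tr H_*(E)$ depends only on the homology classes of the $f_j$ and $g_j$. Indeed, if we add $\p b$ to $f_j$, then we can add $[b,g_j]$ to $h$, and~\eqref{eq:res} changes by $\p\psi(b,g_j)$. The same argument applies to $g_j$, and two choices of $h$ differ by a cycle. This class is natural under morphisms of Tate properads.

The homology of the operad of genus zero surfaces with one output is the BV operad~\cite{Ge}. In particular its product is commutative and its bracket satisfies $[l_x,m_y]=m_{\{x,y\}}$. Using $x,y,z,w$ as names of inputs, put
\begin{equation}\label{eq:fg}
f_1=m_{\{z,w\}}l_x,\qquad g_1=m_y,\qquad f_2=\pm m_{\{x,y\}}l_z,\qquad g_2=m_w .
\end{equation}
Both commutators $[f_j,g_j]$ are, up to sign, multiplication by $\{x,y\}\{z,w\}$. We choose the sign in~\eqref{eq:fg} so that their sum vanishes in $H_2(\cM_{0,6};\Z)$. Represent the four classes by cycles, and choose a $3$-chain in $\cM_{0,6}$ with boundary $[f_1,g_1]+[f_2,g_2]$. Sewing its output to its distinguished input kills this boundary. We denote the class of the resulting cycle by $\gamma\in H_3(\cM_{1,4};\Z)$.

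\begin{theorem}\label{thm:residue}
Let $f_j,g_j$ be any cycles in $E_V$ which represent the operations~\eqref{eq:fg}, and let $h\in E_V$ satisfy $\p h=[f_1,g_1]+[f_2,g_2]$. Then the operation of $\gamma$ with four inputs is represented by~\eqref{eq:res}.
\end{theorem}

\begin{proof}
In $\cO\otimes L$ we have $\psi=0$, and $\tr$ is the sewing map, by Lemma~\ref{lem:L}. So there $\operatorname{Res}(f,g)$ is represented by $\gamma$, tensored with a generator of $L$. By naturality along the zigzag and under the morphism $DP\to E_V$, the operation of $\gamma$ agrees with $\operatorname{Res}(f,g)$ modulo $\tr H_*(E_V)$. This indeterminacy vanishes by Lemma~\ref{lem:null}.
\end{proof}

Now let $W=D^*S^n$ with $n\ge3$ odd, and let $R=\Q$. By Viterbo's isomorphism of BV algebras~\cite{Ab} and Menichi's computation~\cite{Me},
$$
\SH_*(W)=\Lambda[\alpha]\otimes\Q[t],\qquad|\alpha|=-n,\quad|t|=n-1,
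$$
where the generators can be chosen such that $\{\alpha,t\}=1$ and $\{\alpha,\alpha\}=\{t,t\}=0$. By~\cite{CHO,LO} the ring $\SH_*(\p W)$ is $\Lambda[\alpha]\otimes\Q[t,t^{-1}]$.

\begin{proposition}\label{prop:spheres}
The operation of $\gamma$ takes the value $\pm2$ on $(x,y,z,w)=(\alpha t,\,t,\,\alpha t^{-1},\,t)$.
\end{proposition}

\begin{proof}
By Remark~\ref{rem:choices} we may take $H_1$ to be a small Morse function with two critical points. Then $F_1$ has generators of degrees $0$ and $-n$, and its differential vanishes. The copairing has degree $-2n$, so it is a multiple of $q\otimes q$, where $q$ is the odd generator. The pieces $c$ and $\tau c$ are homologous in $\cP$, so the copairing is symmetric. Hence it is zero.

Thus $\nu=0$ on $V$, the term $\tr h$ disappears, and $\pi_\pm$ are chain maps. The space $H_*(V)$ has dimension at most one in each degree. So $\pi_+$ projects onto the span of the monomials $t^k,\alpha t^k$ with $k\ge0$, and $\pi_-$ onto the span of those with $k<0$. For cycles $f,g\in E_V$ with one input and one output, each of the two terms of $\psi(f,g)$ is the value of a cocycle on a cycle of $\cA\otimes\cA$. By the K\"unneth formula, $\psi(f,g)$ can therefore be computed from the maps induced on $H_*(V)$.

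By Theorem~\ref{thm:cone}(b) the bracket on $H_*(V)$ extends the one on $\SH_*(W)$, so it is determined by the Leibniz rule. For Laurent polynomials $\xi,\phi$ we obtain
$$
l_{\alpha\xi}(\phi)=\xi\phi',\qquad l_{\alpha\xi}(\alpha\phi)=\alpha(\xi\phi'-\xi'\phi).
$$
In particular $\{x,y\}=t$ and $\{z,w\}=t^{-1}$. Up to sign, $g_1$ and $g_2$ become multiplication by $t$, while $f_1$ and $f_2$ become the operators
$$
B_1=t^{-1}l_{\alpha t},\qquad B_2=t\,l_{\alpha t^{-1}} .
$$
On $\Q[t,t^{-1}]$ both are equal to $d/dt$. On $\alpha\,\Q[t,t^{-1}]$ they are equal to $d/dt-t^{-1}$ and $d/dt+t^{-1}$, respectively. We have $[B_1,t]=[B_2,t]=1$, and the two commutators must cancel, so the two terms occur with opposite signs. The value of the operation is therefore $\pm\psi(B_1-B_2,t)$.

The operator $B_1-B_2$ is zero on the even part and $-2t^{-1}$ on the odd part. On Laurent polynomials, $\pi_-t^{-1}\pi_+t$ is the projection onto the line spanned by $t^{-1}$, and $\pi_+t^{-1}\pi_-t=0$. Hence $\psi(B_1-B_2,t)=2$.
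\end{proof}

\begin{remark}\label{rem:diverge}
In this example $l_{\alpha t}$ has degree zero, with eigenvalue $k$ on $t^k$ and $k-1$ on $\alpha t^k$ for every $k\in\Z$. The series which would define its ordinary supertrace diverges. So the passage to Tate traces is already needed in order to sew the output of the bracket to one of its inputs.
\end{remark}

\end{document}
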